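\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate,geometry,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Zw}{\Z[\omega]}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Cong}{Cong}
\DeclareMathOperator{\Div}{Div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
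\title[One equation for all rings of integers]{Hilbert's $10^{\text{th}}$ problem for all rings of integers with one equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hilbert's $10^{\text{th}}$ problem is now known to be unsolvable over the ring of integers of every number field, but the equations used to prove this grow with the field.
We show that one polynomial suffices: for each number field $K$, a suitable choice of its parameters turns it into a Diophantine definition of $\Z$ in $\cO_K$.
We deduce that there is an absolute constant $N$ such that the problem is unsolvable in $N$ unknowns over every finitely generated commutative ring of characteristic zero, and such that every computably enumerable subset of $\cO_K^n$ is Diophantine with $N$ unknowns.
The proof uses one curve $y^2+by=x^3$, its Galois conjugate, and Roth's theorem.
\end{abstract}

\maketitle

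\section{Introduction}

\subsection{Historical Remarks}
Hilbert asked for an algorithm deciding whether a polynomial equation has a solution in integers.
By the theorem of Davis, Putnam, Robinson and Matiyasevich (MRDP), the Diophantine subsets of $\Z^n$ are exactly the computably enumerable ones, and so there is no such algorithm.
The theorem gives more: unsolvability already occurs for one family of equations, of fixed degree and in a fixed number of unknowns \cite{Mat}.

J.~Denef and L.~Lipshitz \cite{DL} conjectured that $\Z$ is Diophantine in the ring of integers $\cO_K$ of every number field $K$.
The main stages in the study of this conjecture were the following.
\begin{enumerate}[(a)]
\item Pell equations settled the case of totally real fields and their quadratic extensions \cite{Den75,DL,Den80}.
\item B.~Poonen \cite{Poo} and A.~Shlapentokh \cite{Shl} showed that $\cO_F$ is Diophantine in $\cO_L$ if some elliptic curve has the same positive rank over $F$ and $L$.
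B.~Mazur and K.~Rubin \cite{MR} deduced the conjecture from the finiteness of Shafarevich--Tate groups.
\item N.~Garc\'ia-Fritz and H.~Pasten \cite{GFP}, and then D.~Kundu, A.~Lei and F.~Sprung \cite{KLS}, verified the rank condition for many fields $\Q(\sqrt[3]{p},\sqrt{d})$, using explicit curves.
\item\label{it:KP} P.~Koymans and C.~Pagano \cite{KP}, and L.~Alp\"oge, M.~Bhargava, W.~Ho and A.~Shnidman \cite{ABHS}, proved the conjecture.
Hence Hilbert's problem is unsolvable over every infinite finitely generated commutative ring; see \cite{KPsurvey}.
\item\label{it:BB} Following work of OpenAI \cite{OAI} on Hilbert's problem over $\Q$, M.~Bhargava and A.~Burungale defined $\Z$ in $\Q$ \cite{BB1} and in further number fields \cite{BB2}.
\end{enumerate}

These results treat one field at a time.
The proofs in (\ref{it:KP}) pass to a Galois closure, descend through quadratic extensions to a totally real field, and then apply \cite{Den80}.
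Both the degree and the number of unknowns of the resulting definition grow with $[K:\Q]$.
The equations in \cite{BB2} also depend on $K$, and the version quoted here gives no bound for their number of unknowns.
Bounds have been obtained for special fields, such as $15$ unknowns for real quadratic fields \cite{Sun}.

\subsection{Our results}
We show that the equation need not depend on the field at all.
For a finite set $S$ of finite places of $K$, write $\cO_{K,S}$ for the ring of $S$-integers.

\begin{lthm}[Theorem~\ref{thm:uniform}]\label{thmA}
There is a polynomial $\Phi\in\Z[x,c_1,\dots,c_m,y_1,\dots,y_N]$ with the following property.
For every number field $K$ and every finite set $S$, there is $\mathbf c\in\cO_{K,S}^m$ such that
\[
\Z=\{x\in\cO_{K,S}:\ \Phi(x,\mathbf c,\mathbf y)=0\text{ for some }\mathbf y\in\cO_{K,S}^N\}.
\]
\end{lthm}

The parameters cannot be removed (Remark~\ref{rem:rumely}).
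Theorem~\ref{thmA} implies that Hilbert's problem over $\cO_K$ is unsolvable for equations whose degree and number of unknowns are bounded independently of $K$.
Its proof uses neither rank stability nor \cite{Den80}.

The same uniformity holds for all computably enumerable sets.

\begin{lthm}[Theorem~\ref{thm:ce}]\label{thmB}
There is a constant $N$ such that, for every number field $K$ and every $n$, each computably enumerable subset of $\cO_K^n$ has a Diophantine definition over $\cO_K$ with $N$ unknowns.
\end{lthm}

Finally, we pass to rings of arbitrary dimension.

\begin{lthm}[Theorem~\ref{thm:fg}]\label{thmC}
There is a constant $N$ such that, for every finitely generated commutative ring $R\supseteq\Z$, no algorithm decides whether a system of polynomial equations over $R$ in $N$ unknowns has a solution in $R$.
\end{lthm}

Several ideas are borrowed.
Reading off the index of a point from a congruence in the formal group goes back to \cite{Den78,Poo}.
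The comparison of an elliptic curve with its conjugate is due to \cite{OAI}.
The use of conjugate cubic twists of rank one, and the decomposition in Lemma~\ref{lem:div}, are due to Bhargava and Burungale \cite{BB2}.
Descents governed by linear patterns of primes appear in \cite{KP,ABHS,Zyw}.
We prove all that we need from these sources.
What we add is a way of bounding the index by Roth's theorem, whose exponent is the same for all number fields.
With it, three congruences replace all the arguments that depended on $K$.

The results have three limitations.
We do not compute $N$.
One of the parameters in Theorem~\ref{thmA} depends on the ineffective constant in Roth's theorem.
And we do not treat the following question.

\begin{problem}
Does Theorem~\ref{thmC} extend to infinite finitely generated rings of positive characteristic?
\end{problem}

\subsection*{Organization}
Section~\ref{sec:prelim} collects the facts that we use.
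Section~\ref{sec:strategy} explains the strategy and carries out its three steps.
Theorems~\ref{thmA}, \ref{thmB} and~\ref{thmC} are proved in Sections~\ref{sec:A}, \ref{sec:B} and~\ref{sec:C}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\omega$ is a primitive cube root of unity.
Valuations at finite places are normalized to have value group $\Z$, and $h$ is the absolute logarithmic height.

\subsection{Facts related to Hilbert's $10^{\text{th}}$ problem}
A \emph{Diophantine formula} is built from polynomial equations with integer coefficients by means of $\wedge$, $\vee$ and $\exists$.
It may contain parameters.
We call a formula \emph{fixed} if only the values of its parameters depend on the ring under consideration.
In a domain whose fraction field contains a non-square $d$ of the domain, the condition $f=g=0$ is equivalent to $f^2-dg^2=0$.
Disjunctions are expressed by products.
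So in such domains a fixed Diophantine formula is equivalent to the solvability of one fixed equation, with $d$ as an extra parameter.

We use the MRDP theorem in the following form \cite{Mat}.

\begin{theorem}\label{thm:MRDP}
There is $N_0$ such that every computably enumerable subset of $\Z^5$ is Diophantine over $\Z$ with $N_0$ unknowns.
In particular, there is $U\in\Z[n,x_1,\dots,x_{N_0}]$ such that the set of $n\in\Z$ for which $U(n,\mathbf x)=0$ is solvable in $\Z$ is not computable.
\end{theorem}

\begin{lemma}\label{lem:translate}
Let $R=\cO_{K,S}$, let $M/K$ be an extension of degree $4$ with an automorphism $\sigma$, and let $\cR$ be the integral closure of $R$ in $M$.
Let $\psi(x)$ be a fixed formula over $M$, built by $\wedge$, $\vee$ and $\exists$ from polynomial equations, polynomial inequations, and conditions $y'=\sigma(y)$ and $y\in\cR$.
Then $\{x\in R:\psi(x)\}$ is defined in $R$ by a fixed Diophantine formula.
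\end{lemma}

\begin{proof}
Take as parameters two distinct prime numbers $p,q$ that are not invertible in $R$.
For $x\in R$ we have
\[
x\ne0\iff \exists\, y,\alpha,\beta\in R:\ xy=(1+p\alpha)(1+q\beta).
\]
Indeed, the product on the right is never zero.
Conversely, if $x\neq0$, then $xR$ is the product of an ideal prime to $p$ and an ideal prime to $q$.

Choose a $K$-basis of $M$ beginning with $1$.
Represent an element of $M$ by four numerators in $R$ and a nonzero common denominator.
Take as further parameters the multiplication table, the matrix of $\sigma$ and the parameters of $\psi$, represented in the same way.
Then equations in $M$ and the graph of $\sigma$ become fixed equations over $R$.
An inequation $y\ne0$ becomes $\exists y'\,(yy'=1)$.
Finally, $y\in\cR$ if and only if the characteristic polynomial of $y$ over $K$ has its coefficients in $R$.
\end{proof}

For $0\ne s\in\cR$ and $a,a'\in M$, write $a\prec_s a'$ if $v_\fq(a)\ge v_\fq(s)+v_\fq(a')$ for every prime $\fq$ of $\cR$ dividing $s$.
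This relation is allowed in Lemma~\ref{lem:translate}, because
\[
a\prec_s a'\iff\exists\,\alpha,\beta\in\cR:\ (1+s\alpha)\,a=s\beta a'.
\]
For the implication from left to right when $a'\neq0$, note that the denominator ideal of $a/(sa')$ is prime to $s$.

\subsection{Facts about the curves $y^2+by=x^3$}
Let $M$ be a number field containing $\omega$.
For $b\ne0$ put
\[
E_b:\ y^2+by=x^3,\qquad [\omega](x,y)=(\omega x,y),\qquad \lambda=1-\omega .
\]
The discriminant is $-27b^4$, and $E_b[\lambda]=\{O,(0,0),(0,-b)\}$.
Let $F$ be $M$ or one of its completions.
Descent by $\lambda$ gives an injective homomorphism
\[
\delta:E_b(F)/\lambda E_b(F)\longrightarrow F^\times/F^{\times3},\qquad \delta(x,y)=y\ \text{ if }y\neq0,\qquad \delta(0,0)=b^{-1}.
\]
For a finite place $v$, the group $W_v(b)=\delta(E_b(M_v))$ depends only on the class of $b$ in $M_v^\times/M_v^{\times3}$.
Write the cubic Hilbert symbol additively, as $\langle\ ,\ \rangle_v\in\F_3$.
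We need three standard facts.
\begin{enumerate}[(W1)]
\item $b\in W_v(b)$, since $\delta(0,-b)=-b$.
\item If $v\nmid3$, then $W_v(b)$ has order $\#E_b[\lambda]=3$.
It is generated by $b$ if $3\nmid v(b)$, and it is the group of unit classes if $3\mid v(b)$.
\item $W_v(b)$ is isotropic for $\langle\ ,\ \rangle_v$.
Indeed, the local descent images of an isogeny and of its dual annihilate each other \cite{Cas}, and the dual of $\lambda$ is $-\omega^2\lambda$.
\end{enumerate}

Now assume $b\in\cO_M$, and write $E=E_b$.
In the coordinates $z=-x/y$ and $w=-1/y$ the curve is $w-bw^2=z^3$.
This chart contains $O$, where $z=w=0$, and omits only the point with $x=y=0$.
For a prime $\fq$ and $r\ge1$, put
\[
E^{(r)}(M_\fq)=\{P:\ v_\fq(z(P))\ge r,\ v_\fq(w(P))\ge r\}.
\]
The parameter $z$ identifies this set with the group $\widehat E(\fq^r)$ of the formal group \cite[Chapters IV and VII]{Sil}, whether or not the reduction is good.
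Since $z([\omega]P)=\omega z(P)$, it is a $\Zw$-module, and
\begin{equation}\label{eq:formal}
z([n]P)\equiv n\,z(P)\pmod{z(P)^2}\qquad\bigl(n\in\Zw,\ P\in E^{(1)}(M_\fq)\bigr).
\end{equation}

\subsection{Facts about primes and heights}
The following is a special case of W.~Kai's theorem on linear patterns of primes \cite[\S13]{Kai}.
Results of this type are also used in \cite{KP,ABHS,Zyw}.

\begin{theorem}[Kai]\label{thm:kai}
Let $M$ be a totally complex number field.
There is a finite set $T_M$ of finite places, containing those above $6$, with the following property.
Let $T\supseteq T_M$ be a finite set of finite places, and for $v\in T$ let $\Omega_v\subseteq M_v^2$ be nonempty and open.
Then there are $A,B\in\cO_{M,T}$, with $(A,B)\in\Omega_v$ for all $v\in T$, such that $A$, $B$ and $A+B$ generate three distinct nonzero prime ideals of $\cO_{M,T}$.
\end{theorem}

Let $\cR=\cO_{M,S'}$ with $S'$ finite.
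For $0\ne y\in\cR$ put
\[
\nu(y)=\frac{\log\#(\cR/y\cR)}{[M:\Q]}.
\]
Then $\nu(yy')=\nu(y)+\nu(y')$ and $0\le\nu(y)\le h(y)$.
If $s,t\in\cR$ are coprime and $t\ne0$, then $\nu(t)\le h(s/t)$.
Put
\[
G(X,Y)=(X+Y)(X+2Y)(X+3Y).
\]

\begin{lemma}\label{lem:roth}
There is a constant $C_0$, depending only on $\cR$, such that
\[
h(a/e)\le2\,\nu(G(a,e))+C_0
\]
whenever $a,e\in\cR$, $e\ne0$ and $G(a,e)\neq0$.
\end{lemma}

\begin{proof}
Put $x=a/e$.
For $i=1,2,3$, write $h\bigl(1/(x+i)\bigr)=m_i+n_i$, where $m_i$ is the contribution of $S'$ and the infinite places, and $n_i$ is the contribution of the remaining places.
Then $m_i+n_i=h(x)+O(1)$ and $n_i\le\nu(a+ie)$.
At each place, $x$ is close to at most one of $-1,-2,-3$.
So Roth's theorem over number fields \cite[Theorem~6.2.3]{BG} gives $m_1+m_2+m_3\le\frac52h(x)+O(1)$.
Hence $n_1+n_2+n_3\ge\frac12h(x)-O(1)$.
\end{proof}

\section{Strategy}\label{sec:strategy}

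Fix $R=\cO_{K,S}$.
Choose a biquadratic extension $M/K$ containing $\omega$, and an element $\sigma\in\operatorname{Gal}(M/K)$ of order $2$ fixing $\omega$.
This is possible whether or not $\omega\in K$.
Let $\cR$ be the integral closure of $R$ in $M$.
Fix also a prime $\fp\nmid3$ of $M$ with $\sigma\fp\ne\fp$.

We shall define $\Zw$ in $\cR$ by a fixed formula.
The tasks are these.
\begin{enumerate}
\item Find a curve $E_b$ of rank one over $\Zw$ whose conjugate $E_{\sigma b}$ is a nontrivial cubic twist of it.
Its points then represent the elements $n$ of $\Zw$.
\item Given $\xi\in\cR$ and the point representing $n$, find a condition which forces $s\mid3(\xi-n)$, and which can be met for many $s$ when $\xi=n$.
\item Certify that three such moduli $s$ are together too large to divide $3(\xi-n)$, unless $\xi=n$.
\end{enumerate}

\subsection{Step 1: A curve of rank one}
Curves of the following kind are constructed in \cite[\S3.1]{BB2}.
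We give a short proof.

\begin{proposition}\label{prop:rank}
There is $0\ne b\in\cO_M$ such that $E_b(M)$ has rank one over $\Zw$ and $3\nmid v_\fp(\sigma b/b)$.
\end{proposition}

\begin{proof}
Consider finite sets $T\supseteq T_M$ of finite places, together with elements $b_v\in M_v^\times$ for $v\in T$.
Define the finite groups
\begin{align*}
H_T&=\{d\in M^\times/M^{\times3}:\ 3\mid v(d)\text{ for all }v\notin T\},\\
\Sel_T&=\{d\in H_T:\ d\in W_v(b_v)\text{ for all }v\in T\}.
\end{align*}
Hilbert reciprocity gives
\begin{equation}\label{eq:recip}
\sum_{v\in T}\langle d,d'\rangle_v=0\qquad(d,d'\in H_T).
\end{equation}

\emph{Choosing the local data.}
Take $b_0\in\cO_M$ with $v_\fp(b_0)=1$ and $v_{\sigma\fp}(b_0)=0$.
Start with a set $T$ containing $\sigma\fp$ and the primes dividing $b_0$, and put $b_v=b_0$ for $v\in T$.
By (W1), $\Sel_T$ contains the nontrivial class $b_0$.

Suppose that $\dim\Sel_T\ge2$.
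Pick $1\ne u\in\Sel_T$ and, by the Chebotarev density theorem, a place $v\notin T$ at which $u$ is not a cube.
Adjoin $v$ to $T$, and let $b_v$ be a uniformizer.
Let $d\in\Sel_{T\cup\{v\}}$.
By (W3) and \eqref{eq:recip} for $T\cup\{v\}$, we have $\langle u,d\rangle_v=0$.
Since $u$ is a nontrivial unit class at $v$, it follows that $3\mid v(d)$.
Then $d$ is a cube at $v$ by (W2).
So $\Sel_{T\cup\{v\}}$ is the kernel of the localization of $\Sel_T$ at $v$, and the dimension drops by exactly one.

Repeating this, we reach $\Sel_T=\langle u\rangle$ with $u\ne1$.
Adjoin one more place $v_0$ at which $u$ is not a cube, this time with $b_{v_0}=1$.
By (W2), $\Sel_T$ does not change.

\emph{Choosing the curve.}
For $v\in T$, choose $A_v\in b_vM_v^{\times3}$ so small that $1+A_v\in M_v^{\times 3}$.
Put $B_v=1$ and $C_v=-A_v-B_v$, so that $A_vB_vC_v\in b_vM_v^{\times3}$.
This last property is preserved if we multiply all of $A_{v_0},B_{v_0},C_{v_0}$ by a power of a uniformizer.
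We may therefore assume that $\sum_{v\in T}\langle u,A_v\rangle_v\ne0$.

Theorem~\ref{thm:kai} gives $A,B,C\in\cO_{M,T}$ with $A+B+C=0$, which generate distinct primes $\fq_A,\fq_B,\fq_C$ and lie in the same local cube classes as $A_v,B_v,C_v$ for all $v\in T$.
In particular
\begin{equation}\label{eq:uA}
\sum_{v\in T}\langle u,A\rangle_v\ne0 .
\end{equation}
Put $b=ABC$.
Then $v_\fp(b)\equiv1$ and $v_\fp(\sigma b)\equiv0\pmod3$.
The points $(0,-b)$ and $(-AB,A^2B)$ of $E_b(M)$ have images $b$ and $A^2B$ under $\delta$.
Their valuations at $\fq_A,\fq_B,\fq_C$ are $(1,1,1)$ and $(2,1,0)$.
Together with $(1,0,0)$, these vectors form a basis of $\F_3^3$.

\emph{The descent.}
Let $d\in\delta(E_b(M))$.
By (W2), after multiplying $d$ by an element of $\langle b,A^2B\rangle$, we may write $d=A^jd'$ with $d'\in H_T$.
By (W3) we have $\sum_{v\in T}\langle u,d\rangle_v=0$.
So \eqref{eq:recip} and \eqref{eq:uA} give $3\mid j$, and hence $d\in\Sel_T=\langle u\rangle$.
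By \eqref{eq:uA} and reciprocity, $u$ is a nontrivial unit class at $\fq_A$.
Such a class does not lie in $W_{\fq_A}(b)=\langle b\rangle$.
Thus $d=1$, and $E_b(M)/\lambda E_b(M)$ has dimension $2$ over $\F_3$.

The torsion subgroup contributes $\dim E_b[\lambda]=1$ to this dimension, so the rank over $\Zw$ is one.
Finally, multiply $b$ by a cube to make it integral.
\end{proof}

Fix such a $b$, and put $E=E_b$ and $E'=E_{\sigma b}$.
Since $\sigma$ fixes $\omega$, it induces an isomorphism of $\Zw$-modules $E(M)\to E'(M)$.
Fix a prime number $p\ge5$ that is unramified in $M$ and lies under no place of $S$, and put
\[
\Gamma=\{P\in E(M):\ z(P)\prec_p1,\ w(P)\prec_p1\}=E(M)\cap\bigcap_{\fq\mid p}E^{(1)}(M_\fq).
\]
This is a $\Zw$-submodule of finite index in $E(M)$, and it is torsion-free \cite[IV.3.2 and IV.6.1]{Sil}.
As $\Zw$ is a principal ideal domain, $\Gamma$ is free of rank one.
Fix a generator $P_0$.
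All points of $\Gamma$ and of $\sigma\Gamma$ lie in the chart $(z,w)$.

\subsection{Step 2: Congruences from the conjugate curve}

\begin{definition}
Let $0\neq s\in\cR$ and $\xi\in\cR$.
For two points $U_0,U_1$, both on $E$ or both on $E'$, let $\Cong(s,\xi;U_0,U_1)$ be the condition
\[
z(U_j)\prec_s1\ \text{ and }\ w(U_j)\prec_s1\quad(j=0,1),\qquad z(U_1)-\xi z(U_0)\prec_sz(U_0).
\]
For $P\in\Gamma$, let $\Div(s,\xi,P)$ be the condition that there are $U_0,U_1,V_0,V_1\in\Gamma$ with
\[
U_0+V_0=[3]P_0,\quad U_1+V_1=[3]P,\quad \Cong(s,\xi;U_0,U_1),\quad\Cong(s,\xi;\sigma V_0,\sigma V_1).
\]
\end{definition}

\begin{lemma}\label{lem:cong}
Let $Q_0$ be a point of infinite order in $E(M)$ or $E'(M)$, and let $\alpha_0,\alpha_1\in\Zw$.
If $\Cong(s,\xi;[\alpha_0]Q_0,[\alpha_1]Q_0)$ holds, then $s$ divides $\alpha_1-\xi\alpha_0$ in $\cR$.
\end{lemma}

\begin{proof}
We may assume that $(\alpha_0,\alpha_1)\ne(0,0)$.
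Let $g$ generate the ideal $(\alpha_0,\alpha_1)$ of $\Zw$.
Put $U_j=[\alpha_j]Q_0$ and $Q=[g]Q_0\ne O$.

Let $\fq$ be a prime of $\cR$ with $r=v_\fq(s)\geq1$.
The point $Q$ is a $\Zw$-linear combination of $U_0$ and $U_1$.
So it lies in the formal group, and $r\le v_\fq(z(Q))<\infty$.
By \eqref{eq:formal},
\[
z(U_1)-\xi z(U_0)\equiv\frac{\alpha_1-\xi\alpha_0}{g}\,z(Q)\pmod{z(Q)^2}.
\]
The left side has valuation at least $r+v_\fq(z(U_0))\ge r+v_\fq(z(Q))$, and $z(Q)^2$ also has valuation at least $r+v_\fq(z(Q))$.
Hence $v_\fq\bigl((\alpha_1-\xi\alpha_0)/g\bigr)\ge r$.
\end{proof}

Call a prime $\fq$ of $\cR$ \emph{good} if $\fq\nmid3b\,\sigma(b)$ and $\sigma b/b$ is not a cube modulo $\fq$.

\begin{lemma}\label{lem:div}
Let $n\in\Zw$ and $P=[n]P_0$.
\begin{enumerate}[\textup{(}1\textup{)}]
\item If $\Div(s,\xi,P)$ holds, then $s\mid3(\xi-n)$ in $\cR$.
\item If $s$ generates a good prime of $\cR$, then $\Div(s,n,P)$ holds.
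\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $U_j=[\alpha_j]P_0$ and $V_j=[\beta_j]P_0$.
Then $\sigma V_j=[\beta_j]\sigma P_0$, and we have $\alpha_0+\beta_0=3$ and $\alpha_1+\beta_1=3n$.
By Lemma~\ref{lem:cong}, $s$ divides both $\alpha_1-\xi\alpha_0$ and $\beta_1-\xi\beta_0$.
The sum of these is $3(n-\xi)$.

(2) Let $\fq=s\cR$, with residue field $\F_q$.
Both curves have good reduction at $\fq$.
The Frobenius endomorphisms $\pi$ and $\pi'$ of their reductions commute with $[\omega]$, so they lie in $\Zw$.
Choose $\gamma\in\overline{\F}_q$ with $\gamma^3=\sigma b/b$.
The map $(x,y)\mapsto(\gamma^2x,\gamma^3y)$ is a $\Zw$-linear isomorphism from the reduction of $E$ to that of $E'$.
It shows that $\pi'=\zeta\pi$, where $\zeta$ is the cube root of unity reducing to $\gamma^{2(q-1)}$.
Since $\fq$ is good, $\zeta\ne1$.

Now $\zeta(1-\pi)-(1-\pi')=\zeta-1$ divides $3$.
So $3=\alpha+\beta$ with $\alpha\in(1-\pi)\Zw$ and $\beta\in(1-\pi')\Zw$.
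Put
\[
U_0=[\alpha]P_0,\qquad V_0=[\beta]P_0,\qquad U_1=[n]U_0,\qquad V_1=[n]V_0 .
\]
The endomorphisms $1-\pi$ and $1-\pi'$ kill the $\F_q$-points of the respective reductions.
Hence $U_0$ and $\sigma V_0$ reduce to $O$ modulo $\fq$.
Both conditions $\Cong$ now follow from \eqref{eq:formal}.
\end{proof}

\subsection{Step 3: Large moduli}
Good primes can be found in arithmetic progressions with a highly divisible difference.

\begin{lemma}\label{lem:AP}
For every $0\ne D\in\cR$ there are coprime $s,t\in\cR$, with $t\ne0$ and $D\mid t$, such that $s+t$, $s+2t$ and $s+3t$ generate good primes of $\cR$.
\end{lemma}

\begin{proof}
Let $T\supseteq T_M$ be a finite set containing the places above $S$ and those dividing $b\,\sigma(b)D$.
In particular $\fp\in T$.
Let $s_\fp$ be a unit of $M_\fp$ that is not a cube, and put $s_v=1$ for the other $v\in T$.

Apply Theorem~\ref{thm:kai} with $A=s+t$ and $B=s+3t$, so that $A+B=2(s+2t)$.
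Recall that $2$ is a unit in $\cO_{M,T}$.
We obtain $s,t\in\cO_{M,T}$, as close as we like to $s_v$ and $0$ at each $v\in T$, such that the elements $s+it$ $(i=1,2,3)$ generate distinct primes $\fq_i$ of $\cO_{M,T}$.
In particular $t\ne0$.
If the approximation is close enough, then $s,t\in\cO_M$, we have $D\mid t$ in $\cR$, and at each $v\in T$ the elements $s$ and $s+it$ are units in the cube class of $s_v$.
Thus $s$ and $t$ are coprime, and $s+it$ generates $\fq_i$ in $\cR$.

Put $\kappa=\sigma b/b$.
Since $3\nmid v_\fp(\kappa)$, Hilbert reciprocity gives
\[
\langle\kappa,s+it\rangle_{\fq_i}=-\langle\kappa,s_\fp\rangle_\fp\ne0 .
\]
So $\kappa$ is not a cube modulo $\fq_i$.
\end{proof}

\section{Hilbert's $10^{\text{th}}$ problem for rings of integers}\label{sec:A}

We keep the notation of Section~\ref{sec:strategy}.

\begin{proposition}\label{prop:main}
Let $c=2p^k$, with $k\geq1$ sufficiently large.
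An element $\xi\in\cR$ lies in $\Zw$ if and only if there are $P\in\Gamma$ and $a,e,s,t\in\cR$ such that
\begin{enumerate}[\textup{(}i\textup{)}]
\item $e\ne0$ and $a=e\,z(P)$;
\item $t\ne0$, $s\cR+t\cR=\cR$, and $c\,G(p\xi,1)^4\,G(a,e)^4$ divides $t$;
\item $\Div(s+it,\xi,P)$ holds for $i=1,2,3$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $\xi\in\Zw$.
Take $P=[\xi]P_0$, and choose $a,e$ as in (i).
Both $p\xi$ and $z(P)$ vanish modulo the primes above $p$, and $p\ge5$.
Hence $G(p\xi,1)$ and $G(a,e)$ are nonzero.
Lemma~\ref{lem:AP} gives $s,t$ satisfying (ii), and then (iii) holds by Lemma~\ref{lem:div}(2).

Conversely, suppose that (i)--(iii) hold, and write $P=[n]P_0$ with $n\in\Zw$.
Assume that $\xi\ne n$.
The constants $C_i$ below depend only on $\cR$, $E$, $P_0$ and $p$.
In particular, they do not depend on $k$.

\emph{An upper bound for $\nu(t)$.}
The elements $s+it$ are coprime to the non-unit $t$, so they are nonzero.
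They are pairwise coprime because $2\mid t$.
By Lemma~\ref{lem:div}(1), their product $G(s,t)$ divides $3(\xi-n)\ne0$.
Therefore
\[
\nu(G(s,t))\le h\bigl(3(\xi-n)\bigr)\le h(\xi)+h(n)+\log6 .
\]
Lemma~\ref{lem:roth} now gives
\begin{equation}\label{eq:upper}
\nu(t)\le h(s/t)\le2h(\xi)+2h(n)+C_1 .
\end{equation}

\emph{A lower bound for $\nu(t)$.}
Since $t\ne0$, both $G(p\xi,1)$ and $G(a,e)$ are nonzero.
By (ii) and Lemma~\ref{lem:roth},
\[
\nu(t)\ge k\log p+2h(p\xi)+2h(z(P))-4C_0 .
\]
We have $h(p\xi)\ge h(\xi)-\log p$.
The canonical height of $P$ is $|n|^2\hat h(P_0)$, where $\hat h(P_0)>0$, whereas $h(n)=\log\max(1,|n|)$.
As $z$ is a nonconstant function on $E$, it follows that $h(z(P))\ge h(n)-C_2$.
Thus
\begin{equation}\label{eq:lower}
\nu(t)\ge k\log p+2h(\xi)+2h(n)-C_3 .
\end{equation}
If $k\log p>C_1+C_3$, then \eqref{eq:upper} and \eqref{eq:lower} contradict each other.
Hence $\xi=n\in\Zw$.
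\end{proof}

We can now prove Theorem~\ref{thmA}.

\begin{theorem}\label{thm:uniform}
There is a polynomial $\Phi$ with integer coefficients which, for suitable values of its parameters, defines $\Z$ in each ring $\cO_{K,S}$.
\end{theorem}

\begin{proof}
The conditions of Proposition~\ref{prop:main} involve a fixed number of points, the chord and tangent formulas, the map $\sigma$, the ring $\cR$, and the relations $\prec$.
They form a fixed formula of the type allowed in Lemma~\ref{lem:translate}.
Its parameters are $b$, $p$, $c$ and the coordinates of $P_0$.

By Denef \cite{Den75}, $\Z$ is Diophantine in $\Zw$.
Fix one such definition, take $\omega$ as a further parameter, and restrict each variable to $\Zw$ by Proposition~\ref{prop:main}.
This gives a fixed formula defining $\Z$ in $M$.
Apply Lemma~\ref{lem:translate}, and combine the resulting equations into one.
\end{proof}

\begin{corollary}\label{cor:H10}
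There are constants $N$ and $\Delta$ with the following properties.
\begin{enumerate}[\textup{(}1\textup{)}]
\item Over each ring $\cO_{K,S}$, the solvability of one equation of degree at most $\Delta$ in $N$ unknowns, with coefficients in $\cO_{K,S}$, is undecidable.
\item Over each ring $\cO_K$, the solvability of one equation in $N+1$ unknowns with coefficients in $\Z$ is undecidable.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), take the equations $U(n,\mathbf x)=0$ of Theorem~\ref{thm:MRDP}, restrict each $x_i$ to $\Z$ by Theorem~\ref{thm:uniform}, and combine the equations into one.

For (2), write $K=\Q(\theta)$ with $\theta\in\cO_K$.
Express the coefficients in (1) as polynomials in $\theta$ over $\Q$, and clear denominators.
Replace $\theta$ by a new unknown, required to be a root of the minimal polynomial of $\theta$.
Every such root in $K$ is the image of $\theta$ under an automorphism of $K$, and this automorphism preserves $\cO_K$.
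So solvability is unchanged.
Combine the two equations using a rational integer that is not a square in $K$.
\end{proof}

\begin{remark}\label{rem:rumely}
No Diophantine formula without parameters defines $\Z$ in every $\cO_K$.
Such a formula would define $\Z$ in the union of these rings, the ring of all algebraic integers.
But Hilbert's problem over that ring is solvable, by a theorem of R.~Rumely \cite{Rum}.
\end{remark}

\section{Computably enumerable sets over rings of integers}\label{sec:B}

We now prove Theorem~\ref{thmB}.
Writing an element in an integral basis would cost $[K:\Q]$ unknowns.
We instead identify it inside a computable finite set, as A.~Fehm and G.~Hu do over $\Q$ \cite{FH}.

\begin{theorem}\label{thm:ce}
There is $N$ such that, for all $K$ and $n$, every computably enumerable set $D\subseteq\cO_K^n$ is Diophantine over $\cO_K$ with $N$ unknowns.
\end{theorem}

\begin{proof}
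Write $K=\Q(\theta)$ with $\theta\in\cO_K$.
Put $g(\mathbf x)=\prod_{i}(4x_i^2-1)$, which never vanishes on $\cO_K^n$.
For $0\ne f\in\Z$, let $\Sigma_f$ be the set of $\mathbf x\in\cO_K^n$ with $g(\mathbf x)\mid f$.
The elements $2x_i+1$ and $2x_i-1$ then divide $f$ and differ by $2$.
Unit equations in two unknowns have finitely many solutions, which can be found effectively \cite[Chapter~4]{EG}.
So $\Sigma_f$ is finite and can be computed from $f$.

Put $L_y(\mathbf x)=\sum_ix_iy^i$.
Let $D'\subseteq\Z^5$ consist of the tuples $(f,\ell,r,y,j)$ with $f\ne0$ such that
\[
\text{every }\mathbf x\in\Sigma_f\text{ with }L_y(\mathbf x)-j\in(\ell,\theta-r)\text{ belongs to }D .
\]
The set $D'$ is computably enumerable.
We claim that
\[
\mathbf x\in D\iff\exists\,(f,\ell,r,y,j)\in D':\quad g(\mathbf x)\mid f,\quad L_y(\mathbf x)-j\in(\ell,\theta-r).
\]
The implication from right to left is the definition of $D'$.

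For the converse, let $\mathbf x\in D$, and let $f$ be the norm of $g(\mathbf x)$.
Choose $y\in\Z$ such that $L_y$ is injective on $\Sigma_f$.
There are infinitely many primes of degree one of the form $(\ell,\theta-r)$.
Choose one modulo which $L_y$ stays injective on $\Sigma_f$, and let $j\in\Z$ represent the residue of $L_y(\mathbf x)$.
Then $(f,\ell,r,y,j)\in D'$, which proves the claim.

The two divisibility conditions cost three unknowns.
By Theorems~\ref{thm:MRDP} and~\ref{thm:uniform}, the tuple and its membership in $D'$ cost an absolutely bounded number.
\end{proof}

\section{Hilbert's $10^{\text{th}}$ problem for finitely generated rings}\label{sec:C}

One could reduce a finitely generated ring to a number ring by taking a quotient.
But membership in the kernel costs as many unknowns as the kernel has generators.
In higher dimension we therefore argue directly, with Denef's elliptic curve.

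Put $f(x)=x^3+x+1$.
The curve $y^2=f(x)$ has $j$-invariant $6912/31$, so it has no complex multiplication.
For a transcendental $\tau$, let $\cE$ be the curve $f(1/\tau)\,y^2=f(x)$, with its point $P_1=(1/\tau,1)$.

\begin{theorem}[Denef, Moret-Bailly]\label{thm:MB}
Let $k$ be a field of characteristic zero.
\begin{enumerate}[\textup{(}1\textup{)}]
\item The group $\cE(k(\tau))$ is generated by $P_1$ and points of order $2$.
For $0\ne n\in\Z$ and $[n]P_1=(x_n,y_n)$, the function $\tau x_n/y_n\in\Q(\tau)$ takes the value $n$ at $\tau=0$.
\item Let $C$ be a smooth projective geometrically connected curve over $k$, and let $Q$ be a closed point of $C$.
Then there is $\tau\in k(C)$, with a simple zero at $Q$, such that $\cE(k(C))=\cE(k(\tau))$.
\end{enumerate}
\end{theorem}

\begin{proof}
See \cite[\S3]{Den78} for (1), and \cite[Theorem~1.8 and \S2.3]{MB} for (2).
\end{proof}

\begin{theorem}\label{thm:fg}
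There is $N$ such that, over every finitely generated commutative ring $R\supseteq\Z$, the solvability of systems of polynomial equations in $N$ unknowns is undecidable.
\end{theorem}

\begin{proof}
Some minimal prime $\mathfrak a$ of $R$ meets $\Z$ in $0$.
As $R$ is Noetherian, $\mathfrak a$ is the annihilator of an element $\epsilon$.
An equation $g=0$ over $R/\mathfrak a$ is then equivalent to the equation $\epsilon g=0$ over $R$, in the same unknowns.
So we may assume that $R$ is a domain.
Let $K$ be its fraction field.

\smallskip
\emph{Case 1: $K$ is a number field.}
The normalization of $R$ is a ring $R_0=\cO_{K,S}$, and $cR_0\subseteq R$ for some nonzero integer $c$.
Since $R_0/cR_0$ is finite, there is $j\geq1$ with $x^{2j}\equiv x^j\pmod{cR_0}$ for all $x\in R_0$.
Hence
\[
R_0=\{y/c:\ y\in R,\ (y/c)^{2j}-(y/c)^j\in R\},
\]
because the elements on the right are integral over $R$.
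So each unknown in $R_0$ can be replaced by two unknowns in $R$, and Corollary~\ref{cor:H10}(1) applies.

\smallskip
\emph{Case 2: $K$ is transcendental over $\Q$.}
Choose a transcendence basis $X_1,\dots,X_d$ in $R$.
Let $k$ be the algebraic closure of $\Q(X_1,\dots,X_{d-1})$ in $K$, so that $K=k(C)$ for a curve $C$ as in Theorem~\ref{thm:MB}.
Inverting the nonzero elements of $\Z[X_1,\dots,X_{d-1}]$ in $R$ gives the coordinate ring of an affine curve birational to $C$.
We may therefore choose a closed point $Q$ of $C$ whose local ring is $R_{\mathfrak P}$, for a prime $\mathfrak P$ of $R$ with $\mathfrak P\cap\Z=0$.

Let $\tau$ be given by Theorem~\ref{thm:MB}(2).
Then $2\cE(K)=\Z\cdot[2]P_1$.
On this group put $\rho(x,y)=\tau x/(2y)$ and $\rho(O)=0$, so that $\rho([2n]P_1)\equiv n$ modulo $\tau\,\Q[\tau]_{(\tau)}$.
It follows that $U(n,\mathbf x)=0$ is solvable in $\Z$ if and only if
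\begin{equation}\label{eq:psi}
\exists\,Q_1,\dots,Q_{N_0}\in2\cE(K):\quad U\bigl(n,\rho(Q_1),\dots,\rho(Q_{N_0})\bigr)\in\tau R_{\mathfrak P}.
\end{equation}
This statement has a fixed number of unknowns in $K$.
When it holds, all of them can be taken in $\Q(\tau)$, and the displayed value of $U$ lies in $\tau\,\Q[\tau]_{(\tau)}$.

It remains to express \eqref{eq:psi} over $R$.
Write $\tau=u/e$ with $u\in\mathfrak P$ and $e\in R\setminus\mathfrak P$.
The ring $(R/\mathfrak P)[1/e]$ is finitely generated and contains $\Z$.
So $R$ has maximal ideals $\fn_1,\fn_2\supseteq\mathfrak P$, not containing $e$, with distinct residue characteristics $p$ and $q$.
It also has a maximal ideal $\fn_3$ not containing $u$.
Choose $r\in\fn_1$ with $e\mid1+r$, and $r'\in\fn_3$ with $u\mid1+r'$.
Put
\begin{align*}
W&=\{(1+r\alpha)(1+p\beta)(1+q\gamma)+u\eta:\ \alpha,\beta,\gamma,\eta\in R\},\\
W'&=\{w(1+r'\alpha):\ w\in W,\ \alpha\in R\}.
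\end{align*}
None of the three factors in the definition of $W$ lies in $\mathfrak P$.
Hence $W\cap\mathfrak P=\emptyset$ and $0\notin W'$.

Let $g\in\Z[\tau]$ have degree at most $j$ and nonzero constant term $g_0$.
Then $e^jg(\tau)\in g_0e^j+uR$.
Now $e^j$ divides an element of $1+rR$, and $g_0$ divides a product $(1+p\beta)(1+q\gamma)$.
So $e^jg(\tau)$ divides an element of $W$.
It follows that every element of $\Q[\tau]_{(\tau)}$ has the form $y/w$ with $y\in R$ and $w\in W$.
Each power of $u$ divides an element of $1+r'R$.
So every element of $\Q(\tau)$ has the form $y/w'$ with $y\in R$ and $w'\in W'$.

In \eqref{eq:psi}, replace each inequation $x\neq0$ by $xx'=1$.
Represent each unknown in $K$ as a fraction $y/w'$ with $y\in R$ and $w'\in W'$.
Replace membership in $\tau R_{\mathfrak P}$ by equality with some $\tau y/w$, where $y\in R$ and $w\in W$.
After clearing denominators we obtain a system over $R$, computable from $n$, in an absolutely bounded number of unknowns.
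Any solution of it gives \eqref{eq:psi}.
Conversely, if \eqref{eq:psi} holds, its witnesses in $\Q(\tau)$ give a solution.
The result now follows from Theorem~\ref{thm:MRDP}.
\end{proof}

\end{document}
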